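\documentclass[11pt,a4paper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{microtype}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\T}{\mathsf T}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nnz}{\operatorname{nnz}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ot}{\widetilde O}

\title{Oblivious Sketching of the Gaussian Kernel\\
in Any Dimension and at Any Radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a data-oblivious feature map that spectrally approximates every
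Gaussian kernel matrix of statistical dimension at most $s$ with
$O(\varepsilon^{-2}(s+\log(1/\delta)))$ features, where $\varepsilon$ is the
error and $\delta$ is the failure probability.  The map is computable in
polynomial time, and its guarantee depends on neither the dimension nor the
radius of the data.  Earlier oblivious maps of size polynomial in $s$ required
one of these two quantities to be small.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

The Gaussian kernel matrix of points $x_1,\ldots,x_n\in\R^d$ is the
$n\times n$ matrix $K$ with entries $K_{jk}=\exp(-\|x_j-x_k\|^2/2)$.  Writing
it down takes quadratic time, so kernel methods often replace it by the Gram
matrix $\widetilde K_{jk}=\langle\varphi(x_j),\varphi(x_k)\rangle$ of a feature
map $\varphi\colon\R^d\to\R^r$.  For a regularization parameter $\lambda>0$, we
call $\widetilde K$ an \emph{$(\varepsilon,\lambda)$-approximation} of $K$ if
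\[
  (1-\varepsilon)(K+\lambda I)\preceq\widetilde K+\lambda I
  \preceq(1+\varepsilon)(K+\lambda I).
\]
This is the standard guarantee for kernel ridge regression~\cite{AKM17}.  The
benchmark for the number $r$ of features is the \emph{statistical dimension}
$s_\lambda(K)=\tr(K(K+\lambda I)^{-1})$.  It is attained, up to logarithmic
factors, by methods that first inspect the data~\cite{MM17}.  A random feature
map is \emph{oblivious} if it is drawn without seeing the data, which allows
each point of a stream or of a distributed data set to be processed on its own.
The random Fourier features of Rahimi and Recht~\cite{RR07} are oblivious, but
they can require $\Omega(n/\lambda)$ features even when $s_\lambda(K)$ is far
smaller~\cite{AKM17}.  The following question therefore arises.
\begin{quote}
Does the Gaussian kernel have an efficient oblivious feature map whose size is
governed by the statistical dimension alone?
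\end{quote}

The question goes back to Avron et al.~\cite{AKM17} and Ahle et
al.~\cite{AKK20}; see also~\cite{EMM20}.  Avron et al.\ improved on random
Fourier features for bounded data, at a cost exponential in $d$.  Ahle et al.\
removed the exponential dependence on $d$, but their number of features grows
polynomially with the radius $\max_j\|x_j\|$.  Erd\'elyi, Musco, and
Musco~\cite{EMM20} removed the dependence on the radius for low-dimensional
data.  We remove both restrictions.  Let $\nnz(x)$ be the number of nonzero
coordinates of $x$, put
\[
  \Gamma=\frac{2n}{\varepsilon\delta\min\{1,\lambda\}},
\]
and let $\Ot$ hide factors polynomial in $\log\Gamma$.

\begin{restatable}{theorem}{optimaltheorem}
\label{thm:optimal}
Let $d\geq1$ and $1\leq s\leq n$ be integers, let $\lambda>0$, and let
$0<\varepsilon,\delta<1$.  There is a random map $\varphi\colon\R^d\to\R^r$ with
$r=O(\varepsilon^{-2}(s+\log(1/\delta)))$, whose distribution depends only on
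these parameters, with the following property.  For all
$x_1,\ldots,x_n\in\R^d$ with $s_\lambda(K)\leq s$, the matrix $\widetilde K$ is
an $(\varepsilon,\lambda)$-approximation of $K$ with probability at least
$1-\delta$.  Evaluating $\varphi(x)$ takes
$\Ot(\varepsilon^{-2}s\nnz(x)+\varepsilon^{-4}s^2)$ time.
\end{restatable}

The linear dependence of $r$ on $s$ is necessary, even for maps that depend on
the data (Section~\ref{sec:optimal}).  Since there is no restriction on the
radius, rescaling the points extends the theorem to every bandwidth.

We derive Theorem~\ref{thm:optimal} from a map that has a polylogarithmic factor
more features and whose evaluation time is nearly linear in $s$.

\begin{restatable}{theorem}{fasttheorem}
\label{thm:fast}
For the parameters of Theorem~\ref{thm:optimal}, there is an oblivious random
map $\varphi\colon\R^d\to\R^r$ with $r=O(\varepsilon^{-2}s\log^5\Gamma)$ that can
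be evaluated in $\Ot(\varepsilon^{-2}s(1+\nnz(x)))$ time and has the following
property.  For all $x_1,\ldots,x_n\in\R^d$ with $s_\lambda(K)\leq s$, with
probability at least $1-\delta$, the matrix $\widetilde K$ is an
$(\varepsilon,\lambda)$-approximation of $K$ and satisfies
$\tr(\widetilde K(K+\lambda I)^{-1})\leq2s$.
\end{restatable}

The construction adapts an idea from Koana's algorithm for approximately
counting $k$-paths~\cite{Koana26}.  There the objects to be counted are encoded
as words, and the tensor indexed by these words is compressed by random sign
matrices, one letter at a time.  The Gaussian kernel comes with no words, so we
create them.  We write a Gaussian frequency as a sum of $q$ small independent
increments and draw $m$ candidates for each increment.  Each word in $[m]^q$
then specifies a Fourier feature, and letter-by-letter compression turns these
$m^q$ features into $m$ numbers.  The $m^q$ frequencies are highly dependent,
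because they are built from only $qm$ random vectors.  The new step is to show
that they nevertheless suffice.  The increments that have not yet been drawn
smooth out the effect of the current one, and Gaussian hypercontractivity
quantifies this smoothing with no reference to the dimension.

\paragraph{Related work.}
The compression of a tensor one mode at a time was analyzed by Ahle et
al.~\cite{AKK20} and by Rakhshan and Rabusseau~\cite{RR20}.  Panolan, Saurabh,
Zehavi, and Xue~\cite{PSZX26} also used it to count paths, and recent
treatments in numerical linear algebra include~\cite{CDF26,CEMT26}.  Our sign
matrices are randomized Hadamard matrices.  Their use for spreading mass evenly
over coordinates is due to Ailon and Chazelle~\cite{AC09}.

Ahle et al.\ treat the Gaussian kernel through its Taylor expansion, whose
degree grows with the radius.  Later algorithms for high-dimensional data, both
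oblivious~\cite{SWYZ21,HZA22} and adaptive~\cite{WZ20,WZ22}, also use series
expansions and assume a radius bound.  When the radius is small, some of these
algorithms are faster than ours, since their running times do not contain the
product of $s$ and the input size.  We do not know whether this product can be
avoided at arbitrary radius.  Sampling frequencies according to their leverage
gives a nearly optimal number of features~\cite{Bach17,AKM17}, but the
leverage depends on the data.

A closely related task is to estimate one quadratic form $c^\T Kc$ with signed
coefficients, such as the squared maximum mean discrepancy of two
samples~\cite{GBRSS12}.  Chen and Phillips~\cite{CP17} obtained relative error
for the kernel distance between two points.  For point sets, Phillips and
Tai~\cite{PT20} used the sketch of Ahle et al.\ to obtain relative error plus
an additive error $\alpha$.  Their cost is polylogarithmic in $1/\alpha$ but
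grows with the size of the domain.  Theorem~\ref{thm:distance} gives this type
of guarantee on all of $\R^d$, in time nearly linear in the input size.

\paragraph{Organization.}
Section~\ref{sec:preliminaries} fixes notation and collects the probabilistic
tools.  Section~\ref{sec:algorithm} defines the feature map and proves
Theorem~\ref{thm:fast}.  Section~\ref{sec:applications} proves
Theorem~\ref{thm:optimal} and treats kernel distances, other radial kernels,
and one-pass regression.

\section{Preliminaries}
\label{sec:preliminaries}

We write $[m]=\{1,\ldots,m\}$.  The norm $\|\cdot\|$ is the Euclidean norm of a
vector or the operator norm of a matrix, and $\|\cdot\|_{\mathrm F}$ is the
Frobenius norm.  The conjugate transpose of $A$ is $A^*$, and $A\circ A'$ is the
entrywise product.  For a real random variable $X$, put
$\|X\|_{L^p}=(\E|X|^p)^{1/p}$.  We abbreviate the Gaussian distribution
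$\mathcal N(0,\tau I_d)$ to $\mathcal N(\tau)$.  Running times count real
arithmetic operations, where a square root, a sine, a cosine, or a Gaussian
sample has unit cost.

\paragraph{Kernel matrices.}
Fix $x_1,\ldots,x_n\in\R^d$.  For $\tau\geq0$, let $K_\tau$ be the matrix with
entries $\exp(-\tau\|x_j-x_k\|^2/2)$.  Thus $K_1=K$, the matrix $K_0$ is the
all-ones matrix, and $K_\tau\circ K_\theta=K_{\tau+\theta}$.  For
$\omega\in\R^d$, let $U(\omega)$ be the diagonal unitary matrix with entries
$e^{\ii\langle\omega,x_j\rangle}$.  Then $U(\omega+\xi)=U(\omega)U(\xi)$.  By the
formula for the characteristic function of a Gaussian, every
$A\in\C^{n\times n}$ satisfies
\begin{equation}
\label{eq:averaging}
  \E_{\omega\sim\mathcal N(\tau)}\bigl(U(\omega)AU(\omega)^*\bigr)=A\circ K_\tau.
\end{equation}
In particular, $A\succeq0$ implies $A\circ K_\tau\succeq0$.

\paragraph{Random signs.}
Let $\sigma_1,\ldots,\sigma_m$ be independent uniform signs, let
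$v_1,\ldots,v_m$ be complex vectors, and let $p\geq1$ be an integer.  Then
\begin{equation}
\label{eq:khintchine}
  \Bigl\|\,\bigl\|\textstyle\sum_b\sigma_bv_b\bigr\|^2\Bigr\|_{L^p}
  \leq(2p-1)\sum_b\|v_b\|^2.
\end{equation}
For real scalars, this is Khintchine's inequality~\cite[Chapter~9]{OD14}.  The
general case follows by applying the scalar case to the real and imaginary
parts of each coordinate and using the triangle inequality in $L^p$.

\paragraph{Matrix martingales.}
We use Tropp's matrix Freedman inequality~\cite[Theorem~1.2]{Tropp11} in the
following form.  Let $D_1,\ldots,D_M$ be a martingale difference sequence of
Hermitian $N\times N$ matrices, and let $\E_{k-1}$ denote expectation
conditioned on the past.  Suppose that $\|D_k\|\leq L$ for all $k$ and
$\|\sum_k\E_{k-1}(D_k^2)\|\leq v$ almost surely.  Then, for every $\eta>0$,
\begin{equation}
\label{eq:freedman}
  \Pr\Bigl[\max_{k\leq M}\|D_1+\cdots+D_k\|\geq\eta\Bigr]
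  \leq2N\exp\Bigl(-\frac{\eta^2/2}{v+L\eta/3}\Bigr).
\end{equation}

\paragraph{Gaussian smoothing.}
Let $v$ and $v'$ be independent with distribution $\mathcal N(1)$.  For a
bounded measurable $g\colon\R^d\to\R$ and $0\leq\rho\leq1$, put
$(T_\rho g)(v)=\E_{v'}\,g(\rho v+\sqrt{1-\rho^2}\,v')$.  Nelson's
hypercontractive inequality~\cite{Nelson73} (see
also~\cite[Chapter~11]{OD14}) states that
$\|(T_\rho g)(v)\|_{L^p}\leq\|g(v)\|_{L^{p'}}$ whenever $1\leq p'\leq p$ and
$\rho^2(p-1)\leq p'-1$.  We need one consequence of it.

\begin{lemma}
\label{lem:smoothing}
Let $\tau,\mu,\Lambda>0$ and $0\leq\theta\leq\tau$.  Let
$h\colon\R^d\to[0,e^\Lambda\mu]$ be measurable with
$\E_{\xi\sim\mathcal N(\tau)}h(\xi)\leq\mu$, and define
$u(\omega)=\E_{\xi\sim\mathcal N(\tau-\theta)}h(\omega+\xi)$.  Then, for
$\omega\sim\mathcal N(\theta)$ and every $p\geq1$,
\[
  \|u(\omega)\|_{L^p}\leq\mu\exp\bigl(\Lambda(p-1)\theta/\tau\bigr).
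\]
\end{lemma}

\begin{proof}
Put $g(v)=h(\sqrt\tau\,v)$, $\rho=\sqrt{\theta/\tau}$, and
$p'=1+(p-1)\rho^2$.  Then $u(\sqrt\theta\,v)=(T_\rho g)(v)$, so
$\|u(\omega)\|_{L^p}\leq\|g(v)\|_{L^{p'}}$.  The two assumptions on $h$ give
$\E(g(v)^{p'})\leq(e^\Lambda\mu)^{p'-1}\mu$.  Therefore
$\|g(v)\|_{L^{p'}}\leq\mu e^{\Lambda(p'-1)/p'}\leq\mu e^{\Lambda(p'-1)}$.
\end{proof}

\section{The algorithm}
\label{sec:algorithm}

This section is devoted to the proof of Theorem~\ref{thm:fast}.

\fasttheorem*

We first define the map for general parameters.  We then show that no single
feature is likely to have a large effect, and finally add up the errors of all
features by a martingale argument.

\subsection{Constructing the feature map}
\label{sec:map}

Let $q\geq1$, let $m$ be a power of two, and let $\theta_1,\ldots,\theta_q>0$
have sum one.  Let $H\in\{-1,1\}^{m\times m}$ be the Walsh--Hadamard matrix, so
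that $H/\sqrt m$ is orthogonal.  For all $t\in[q]$ and $a\in[m]$, independently
draw a uniform sign $\sigma_{t,a}$ and a vector
$\omega_{t,a}\sim\mathcal N(\theta_t)$.

For $x\in\R^d$, let $z_0(x)\in\C^m$ be the first standard basis vector.  In
round $t=1,\ldots,q$, compute $z_t(x)\in\C^m$ by
\begin{equation}
\label{eq:recurrence}
  z_t(x)_a=e^{\ii\langle\omega_{t,a},x\rangle}\cdot
  \frac1{\sqrt m}\sum_{b=1}^mH_{ab}\,\sigma_{t,b}\,z_{t-1}(x)_b.
\end{equation}
The feature vector $\varphi(x)\in\R^{2m}$ lists the real and imaginary parts of
$z_q(x)$.  Each round applies a unitary matrix, so $\|z_t(x)\|=1$ for all $t$.
With the fast Walsh--Hadamard transform, $\varphi(x)$ is computed in
\begin{equation}
\label{eq:time}
  O\bigl(qm(\nnz(x)+\log m)\bigr)
\end{equation}
time.  Drawing the map takes $O(qmd)$ time.

Unrolling~\eqref{eq:recurrence} expresses $z_q(x)_a$ as a signed sum of the
terms
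\[
  m^{-q/2}\exp\bigl(\ii\langle\omega_{1,a_1}+\cdots+\omega_{q,a_q},x\rangle\bigr)
\]
over all words $(a_1,\ldots,a_q)\in[m]^q$ with $a_q=a$.  This is the
compression described in the introduction.

For the analysis, we view each coordinate as a vector indexed by the data
points.  Define
\[
  z_{t,a}=\bigl(z_t(x_j)_a\bigr)_{j\in[n]}\in\C^n,
  \qquad
  y_{t,a}=\frac1{\sqrt m}\sum_{b=1}^mH_{ab}\,\sigma_{t,b}\,z_{t-1,b},
  \qquad
  G_t=\sum_{a=1}^mz_{t,a}z_{t,a}^*.
\]
Then $z_{t,a}=U(\omega_{t,a})y_{t,a}$, and all entries of $y_{t,a}$ have modulus
at most one.  Moreover, $G_0=K_0$ and $\widetilde K=\operatorname{Re}G_q$.  The
orthogonality of $H/\sqrt m$ gives
\begin{equation}
\label{eq:orthogonality}
  \sum_{a=1}^my_{t,a}y_{t,a}^*=G_{t-1}.
\end{equation}

Let $\tau_t=1-\theta_1-\cdots-\theta_t$ be the variance that remains after round
$t$, and put
\[
  C_{t,a}=(z_{t,a}z_{t,a}^*)\circ K_{\tau_t},
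  \qquad
  A_t=G_t\circ K_{\tau_t}=\sum_{a=1}^mC_{t,a}.
\]
These matrices are positive semidefinite, with $A_0=K$ and $A_q=G_q$.  Let
$\mathcal F_t$ be the $\sigma$-algebra generated by the first $t-1$ rounds and
the signs of round $t$.  It determines every $y_{t,a}$.
By~\eqref{eq:averaging} and~\eqref{eq:orthogonality},
\begin{equation}
\label{eq:martingale}
  \E(C_{t,a}\mid\mathcal F_t)=(y_{t,a}y_{t,a}^*)\circ K_{\tau_{t-1}}
  \qquad\text{and}\qquad
  \sum_{a=1}^m\E(C_{t,a}\mid\mathcal F_t)=A_{t-1}.
\end{equation}
In particular, $\E(G_q)=K$, so the map is unbiased for every choice of
parameters.

\subsection{Bounding the weight of one feature}
\label{sec:weight}

We now choose the parameters.  Let $\Lambda=\lceil c_0\ln\Gamma\rceil$, where
$c_0$ is a large absolute constant.  Let $q=2\Lambda^3+1$, and let $m$ be the
least power of two with $m\geq2400\,q\Lambda^2s/\varepsilon^2$.  Determine the
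variances $\theta_t=\tau_{t-1}-\tau_t$ by
\[
  \tau_t=(1-\Lambda^{-2})^t\quad(0\leq t<q),
  \qquad\tau_q=0.
\]
Thus $\theta_t=\tau_{t-1}/\Lambda^2$ for $t<q$, and
$\theta_q=\tau_{q-1}\leq e^{-2\Lambda}$.  Since $s\leq n$, we have
$qm=O(\Lambda^8\Gamma^3)$.  For sufficiently large $c_0$, it follows that
$\Lambda\geq2$ and
\begin{equation}
\label{eq:slack}
  100\,qmn^2e^{-\Lambda}\leq\varepsilon\delta\min\{1,\lambda\}^2.
\end{equation}

Let $B=(K+\lambda I)^{-1/2}$, and define the \emph{weight} of a positive
semidefinite matrix $A$ to be $w(A)=\tr(BAB)$.  Note that
$w(K)=s_\lambda(K)\leq s$.  Put
\[
  h_{t,a}(\xi)=\|BU(\xi)y_{t,a}\|^2,
  \qquad
  \mu_{t,a}=\E(w(C_{t,a})\mid\mathcal F_t),
  \qquad
  \mu=\frac{11\Lambda s}{m}.
\]
We have $0\leq h_{t,a}\leq n/\lambda$, since $\|B\|^2\leq1/\lambda$ and
$\|y_{t,a}\|^2\leq n$.  By~\eqref{eq:averaging} and~\eqref{eq:martingale},
\begin{equation}
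\label{eq:weights}
  w(C_{t,a})=\E_{\xi\sim\mathcal N(\tau_t)}h_{t,a}(\omega_{t,a}+\xi)
  \qquad\text{and}\qquad
  \mu_{t,a}=\E_{\xi\sim\mathcal N(\tau_{t-1})}h_{t,a}(\xi).
\end{equation}
In particular, $w(C_{t,a})\leq n/\lambda$ always holds.

The first lemma says that the random signs divide the total weight almost
evenly among the $m$ coordinates.

\begin{lemma}
\label{lem:mixing}
Fix an outcome of the first $t-1$ rounds with $w(A_{t-1})\leq2s$.  Then
$\Pr[\mu_{t,a}>\mu]\leq e^{-\Lambda}$ for every $a\in[m]$.
\end{lemma}

\begin{proof}
The function $y\mapsto w((yy^*)\circ K_{\tau_{t-1}})$ is a positive semidefinite
Hermitian form, so it equals $\|My\|^2$ for some matrix $M$.  We have
$\sum_b\|Mz_{t-1,b}\|^2=w(A_{t-1})\leq2s$ and
\[
  \mu_{t,a}=\Bigl\|\frac1{\sqrt m}\sum_{b=1}^m
  \sigma_{t,b}H_{ab}\,Mz_{t-1,b}\Bigr\|^2.
\]
Inequality~\eqref{eq:khintchine} with $p=\Lambda$ gives
$\|\mu_{t,a}\|_{L^\Lambda}\leq4\Lambda s/m\leq\mu/e$.  The lemma follows from
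Markov's inequality applied to $\mu_{t,a}^\Lambda$.
\end{proof}

The second lemma says that drawing a frequency rarely increases the weight of a
coordinate by more than a constant factor.

\begin{lemma}
\label{lem:tail}
If $\mu_{t,a}\leq\mu$, then
$\Pr[w(C_{t,a})>8\mu\mid\mathcal F_t]\leq e^{-\Lambda}$.
\end{lemma}

\begin{proof}
Condition on $\mathcal F_t$, and abbreviate $h=h_{t,a}$, $y=y_{t,a}$, and
$\omega=\omega_{t,a}$.

Suppose that $t<q$.  Since $\mu\geq1/m$, inequality~\eqref{eq:slack} gives
$h\leq n/\lambda\leq e^\Lambda\mu$.  By~\eqref{eq:weights}, we may apply
Lemma~\ref{lem:smoothing} with $\tau=\tau_{t-1}$, $\theta=\tau/\Lambda^2$, and
$p=\Lambda$.  It yields $\|w(C_{t,a})\|_{L^\Lambda}\leq e\mu$.  Markov's
inequality and $e^2<8$ complete this case.

In the last round no smoothing remains, and $w(C_{q,a})=h(\omega)$.  We use
instead that $U=U(\omega)$ almost commutes with $K$.  The reason is that close
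points receive almost the same phase, while distant points have a negligible
kernel entry.  Write $\Delta_{jk}=x_j-x_k$.  Since $|e^{\ii u}-1|\leq|u|$ for
real $u$,
\[
  \E\|U^*KU-K\|_{\mathrm F}^2
  \leq\sum_{j,k}e^{-\|\Delta_{jk}\|^2}\,\E\langle\omega,\Delta_{jk}\rangle^2
  =\theta_q\sum_{j,k}\|\Delta_{jk}\|^2e^{-\|\Delta_{jk}\|^2}
  \leq n^2e^{-2\Lambda}.
\]
Let $\mathcal E$ be the event that $\|U^*KU-K\|\leq\lambda/2$.  By Markov's
inequality and~\eqref{eq:slack}, it fails with probability at most
$4n^2e^{-2\Lambda}/\lambda^2\leq e^{-\Lambda}\leq1/4$.  On $\mathcal E$ we have
\[
  \tfrac12(K+\lambda I)\preceq U^*(K+\lambda I)U\preceq\tfrac32(K+\lambda I).
\]
Taking inverses gives $\frac23B^2\preceq U^*B^2U\preceq2B^2$.  As
$h(\omega)=y^*U^*B^2Uy$, this shows that $\frac23h(0)\leq h(\omega)\leq2h(0)$ on
$\mathcal E$.  The lower bound implies
$\mu\geq\E\,h(\omega)\geq\frac34\cdot\frac23h(0)=\frac12h(0)$.  The upper bound
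then gives $h(\omega)\leq4\mu$ on $\mathcal E$.
\end{proof}

\subsection{Summing the errors}
\label{sec:summing}

Lemma~\ref{lem:mixing} requires a bound on $w(A_{t-1})$, and a bound on the
operator norm of $B(A_{t-1}-K)B$ does not provide one.  We therefore track the
weight as an extra diagonal entry.  For positive semidefinite $A$, define the
$(n+1)\times(n+1)$ matrix
\[
  \Psi(A)=\begin{pmatrix}BAB&0\\0&w(A)/s\end{pmatrix}.
\]
This matrix is positive semidefinite and depends linearly on $A$.  Since
$s\geq1$, we have $\|\Psi(A)\|\leq w(A)$.  Moreover, $\|\Psi(K)\|\leq1$, and
$\|\Psi(A)\|\leq2$ implies $w(A)\leq2s$.

\begin{lemma}
\label{lem:spectral}
With probability at least $1-\delta$, we have
$\|\Psi(G_q)-\Psi(K)\|\leq\varepsilon$.
\end{lemma}

\begin{proof}
Put $L=8\mu$.  The choice of $m$ gives $L\leq\varepsilon^2/(24q\Lambda)$.  Let
$\mathcal G_t\in\mathcal F_t$ be the event that $\|\Psi(A_{t-1})\|\leq2$ and
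$\mu_{t,a}\leq\mu$ for all $a\in[m]$.  Define
\[
  V_{t,a}=\Psi(C_{t,a})\cdot\mathbf 1[\mathcal G_t]\cdot
  \mathbf 1[w(C_{t,a})\leq L],
  \qquad
  D_{t,a}=V_{t,a}-\E(V_{t,a}\mid\mathcal F_t).
\]
Given $\mathcal F_t$, the matrix $V_{t,a}$ depends only on $\omega_{t,a}$, and
these vectors are independent.  Hence the matrices $D_{t,a}$, listed in
lexicographic order, form a martingale difference sequence.

\begin{claim}
With probability at least $1-2(n+1)e^{-\Lambda}$, every partial sum of this
sequence has norm at most $\varepsilon/2$.
\end{claim}

\begin{proof}
We have $0\preceq V_{t,a}\preceq LI$, and therefore $\|D_{t,a}\|\leq L$ and
$V_{t,a}^2\preceq LV_{t,a}$.  By~\eqref{eq:martingale},
\[
  \sum_a\E(D_{t,a}^2\mid\mathcal F_t)
  \preceq\sum_a\E(V_{t,a}^2\mid\mathcal F_t)
  \preceq L\cdot\mathbf 1[\mathcal G_t]\cdot\Psi(A_{t-1})
  \preceq2LI.
\]
Apply~\eqref{eq:freedman} with $v=2qL$ and $\eta=\varepsilon/2$.  The claim
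follows because
\[
  \frac{\varepsilon^2/8}{2qL+L\varepsilon/6}
  \geq\frac{\varepsilon^2}{24qL}\geq\Lambda.\qedhere
\]
\end{proof}

We exclude three bad events:
\begin{enumerate}
\item[(a)] some partial sum has norm greater than $\varepsilon/2$;
\item[(b)] for some $t$, we have $\|\Psi(A_{t-1})\|\leq2$ but $\mathcal G_t$
  fails;
\item[(c)] for some $t$ and $a$, the event $\mathcal G_t$ holds but
  $w(C_{t,a})>L$.
\end{enumerate}
By Lemmas~\ref{lem:mixing} and~\ref{lem:tail}, each of (b) and (c) has
probability at most $qme^{-\Lambda}$.  By the claim and~\eqref{eq:slack}, the
total probability of the three events is at most $\delta$.

Suppose that none of them occurs.  We show by induction on $t$ that
$\|\Psi(A_t)-\Psi(K)\|\leq\varepsilon$.  This holds for $t=0$, since $A_0=K$.
Assume that it holds for all indices smaller than $t$.  For every $t'\leq t$, we
then have $\|\Psi(A_{t'-1})\|\leq1+\varepsilon\leq2$.  So $\mathcal G_{t'}$
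holds because (b) is excluded, and $V_{t',a}=\Psi(C_{t',a})$ for all $a$ because
(c) is excluded.  Using~\eqref{eq:martingale}, we obtain
\begin{align*}
  \Psi(A_t)-\Psi(K)
  &=\sum_{t'\leq t}\sum_a
    \bigl(\Psi(C_{t',a})-\E(\Psi(C_{t',a})\mid\mathcal F_{t'})\bigr)\\
  &=\sum_{t'\leq t}\sum_aD_{t',a}
   -\sum_{t'\leq t}\sum_a
    \E\bigl(\Psi(C_{t',a})\,\mathbf 1[w(C_{t',a})>L]\bigm|\mathcal F_{t'}\bigr).
\end{align*}
The first double sum has norm at most $\varepsilon/2$.  Each term of the second
has norm at most $(n/\lambda)e^{-\Lambda}$, by Lemma~\ref{lem:tail} and the
bound $\|\Psi(C_{t',a})\|\leq w(C_{t',a})\leq n/\lambda$.
By~\eqref{eq:slack}, the second double sum also has norm at most
$\varepsilon/2$.  This completes the induction, and the case $t=q$ is the lemma.
\end{proof}

On the event of Lemma~\ref{lem:spectral}, we have
$\|B(G_q-K)B\|\leq\varepsilon$ and $\tr(BG_qB)\leq2s$.  The matrices $B$ and $K$
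are real, and taking the real part of a Hermitian matrix preserves its trace and
does not increase its norm.  Both bounds therefore hold with
$\widetilde K=\operatorname{Re}G_q$ in place of $G_q$.  The first says exactly
that $\widetilde K$ is an $(\varepsilon,\lambda)$-approximation of $K$, and the
second is the trace bound of Theorem~\ref{thm:fast}.

\paragraph{Running time.}
We have $q=O(\log^3\Gamma)$ and $r=2m=O(\varepsilon^{-2}s\log^5\Gamma)$.
Substituting these values into~\eqref{eq:time} gives the evaluation time
$\Ot(\varepsilon^{-2}s(1+\nnz(x)))$.  The parameters $q$, $m$, and $\theta_t$
depend only on $n,s,\lambda,\varepsilon,\delta$, so the map is oblivious.  This
proves Theorem~\ref{thm:fast}.

\section{Applications}
\label{sec:applications}

We first remove the logarithmic factors from the number of features.  We then
use the same map for three further tasks.

\subsection{The optimal number of features}
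\label{sec:optimal}

We use the following result of Cohen, Nelson, and Woodruff~\cite{CNW16}.  There
is a constant $c_1$ such that, for every integer $k\geq1$ and all
$0<\varepsilon',\delta'<1/2$, a matrix $\Pi$ with
$r\geq c_1(k+\log(1/\delta'))/\varepsilon'^2$ rows and independent uniform
entries in $\{\pm1/\sqrt r\}$ satisfies
\begin{equation}
\label{eq:cnw}
  \|A^\T\Pi^\T\Pi A-A^\T A\|
  \leq\varepsilon'\bigl(\|A\|^2+\|A\|_{\mathrm F}^2/k\bigr)
\end{equation}
with probability at least $1-\delta'$, for every fixed real matrix $A$.

\optimaltheorem*

\begin{proof}
Let $\varphi_0\colon\R^d\to\R^{r_0}$ be the map of Theorem~\ref{thm:fast} with
error $\varepsilon/2$ and failure probability $\delta/2$.  Draw $\Pi$
independently, with $k=s$, $\varepsilon'=\varepsilon/8$, and $\delta'=\delta/2$,
and define $\varphi(x)=\Pi\varphi_0(x)$.

Let $Z$ be the matrix with columns $\varphi_0(x_1),\ldots,\varphi_0(x_n)$, let
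$B=(K+\lambda I)^{-1/2}$, and put $A=ZB$.  If $\varphi_0$ succeeds, then
$\|A^\T A-BKB\|\leq\varepsilon/2$, $\|A\|^2\leq2$, and
$\|A\|_{\mathrm F}^2\leq2s$.  The right-hand side of~\eqref{eq:cnw} is then at
most $\varepsilon/2$.  Since $B\widetilde KB=A^\T\Pi^\T\Pi A$, we conclude that
$\|B(\widetilde K-K)B\|\leq\varepsilon$ with probability at least $1-\delta$.
Multiplication by $\Pi$ takes $O(rr_0)=\Ot(\varepsilon^{-4}s^2)$ time.
\end{proof}

To see that $s$ features can be necessary, take $n=s$ points so far apart that
$K\succeq I/2$, and let $\lambda=1$.  If $r<s$, then $\widetilde Kv=0$ for some
unit vector $v$.  An $(\varepsilon,1)$-approximation then satisfies
$\frac32(1-\varepsilon)\leq1$, which is impossible for $\varepsilon<1/3$.

\subsection{Kernel distance}
\label{sec:distance}

If $c$ assigns weight $1/n_1$ to each of $n_1$ points and weight $-1/n_2$ to
each of $n_2$ further points, then $c^\T Kc$ is the squared kernel distance, or
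maximum mean discrepancy, between the two samples.  Because of cancellation, it
can be much smaller than $\|c\|_1^2$.  For one such quadratic form, a
logarithmic number of features suffices, whatever the statistical dimension.

\begin{theorem}
\label{thm:distance}
Let $0<\varepsilon,\alpha,\delta<1$, let $q=\lceil\ln(1/\alpha)\rceil$, and let
$m$ be the least power of two with $m\geq536\,q/\varepsilon^2$.  Given
$x_1,\ldots,x_n\in\R^d$ and $c\in\R^n$, a one-pass randomized algorithm returns
$\widehat Y$ such that
\[
  \Pr\bigl[\,|\widehat Y-c^\T Kc|\leq\varepsilon\,c^\T Kc+\alpha\|c\|_1^2\,\bigr]
  \geq1-\delta.
\]
It runs in
$O\bigl(\varepsilon^{-2}q^2\log(2/\delta)\,(d+n\log m+\sum_j\nnz(x_j))\bigr)$
time.
\end{theorem}

\begin{proof}
Assume that $c\neq0$.  Use the map of Section~\ref{sec:map} with $\theta_t=1/q$
for all $t$, and compute
$Y=\|\sum_jc_j\varphi(x_j)\|^2=c^\T G_qc$.  We know that $\E(Y)=c^\T Kc$.  To
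bound the second moment, define
\[
  P_t(\xi)=\sum_{a=1}^m|c^\T U(\xi)z_{t,a}|^2
  \qquad\text{and}\qquad
  M_t(\xi,\xi')=\E\bigl(P_t(\xi)P_t(\xi')\bigr).
\]
Then $Y=P_q(0)$, and $P_0$ is the deterministic function
$h(\xi)=|\sum_jc_je^{\ii\langle\xi,x_j\rangle}|^2$.

\begin{claim}
Let $\omega,\omega'\sim\mathcal N(1/q)$ be independent.  For all $t\in[q]$ and
$\xi,\xi'\in\R^d$,
\[
  M_t(\xi,\xi')\leq\E\,M_{t-1}(\xi+\omega,\xi'+\omega')
  +\frac9m\,\E\,M_{t-1}(\xi+\omega,\xi'+\omega).
\]
\end{claim}

\begin{proof}
Fix the first $t-1$ rounds, and put $f_a(\zeta)=|c^\T U(\zeta)y_{t,a}|^2$.  Then
$P_t(\xi)=\sum_af_a(\xi+\omega_{t,a})$.  Averaging over the frequencies of round
$t$ turns $P_t(\xi)P_t(\xi')$ into
\[
  \E_{\omega,\omega'}\sum_{a\neq b}f_a(\xi+\omega)f_b(\xi'+\omega')
  +\E_\omega\sum_af_a(\xi+\omega)f_a(\xi'+\omega).
\]
By~\eqref{eq:orthogonality}, we have $\sum_af_a(\zeta)=P_{t-1}(\zeta)$.  The
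first sum is therefore at most $P_{t-1}(\xi+\omega)P_{t-1}(\xi'+\omega')$.  With
respect to the signs of round $t$, inequality~\eqref{eq:khintchine} gives
$\|f_a(\zeta)\|_{L^2}\leq3P_{t-1}(\zeta)/m$.  By Cauchy--Schwarz, the average of
the second sum over these signs is at most
$(9/m)P_{t-1}(\xi+\omega)P_{t-1}(\xi'+\omega)$.  It remains to average over the
first $t-1$ rounds.
\end{proof}

Apply the claim $q$ times, starting from $M_q(0,0)$, and group the terms by the
number $k$ of rounds in which the two arguments receive the same increment.
This gives
\[
  \E(Y^2)\leq\sum_{k=0}^q\binom qk\Bigl(\frac9m\Bigr)^k
  \E_{\omega\sim\mathcal N(k/q)}\bigl(u_k(\omega)^2\bigr),
  \qquad
  u_k(\omega)=\E_{\xi\sim\mathcal N(1-k/q)}h(\omega+\xi).
\]
Since $\E_{\xi\sim\mathcal N(1)}h(\xi)=c^\T Kc$, the term with $k=0$ is
$(\E Y)^2$.  Put $\mu=c^\T Kc+\alpha\|c\|_1^2$, so that
$h\leq\|c\|_1^2\leq e^q\mu$.  Lemma~\ref{lem:smoothing} with $\tau=1$,
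$\theta=k/q$, $\Lambda=q$, and $p=2$ gives
$\E(u_k(\omega)^2)\leq e^{2k}\mu^2$.  Hence
\[
  \Var(Y)\leq\bigl((1+9e^2/m)^q-1\bigr)\mu^2
  \leq(e^{67q/m}-1)\mu^2\leq\frac{134q}{m}\mu^2\leq\frac{\varepsilon^2\mu^2}4.
\]
By Chebyshev's inequality, $|Y-c^\T Kc|\leq\varepsilon\mu$ with probability at
least $3/4$.  Return the median of $O(\log(2/\delta))$ independent copies of $Y$.
Each copy only needs the running sum $\sum_jc_j\varphi(x_j)$, and the time bound
follows from~\eqref{eq:time}.
\end{proof}

\subsection{Other radial kernels}
\label{sec:radial}

Let $\nu$ be a probability measure on $(0,\infty)$, and consider the kernel
$\int\exp(-\tau\|x-y\|^2/2)\,d\nu(\tau)$.  We say that $\nu$ has
\emph{polynomial tails} if $\nu([1/T,T))\geq1-O(T^{-b})$ as $T\to\infty$, for
some constant $b>0$.  Examples include the Cauchy kernel
$(1+\|x-y\|^2/2)^{-1}$, where $\nu$ is the exponential distribution, and the
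kernel $e^{-\|x-y\|}$, where $\nu$ is the L\'evy distribution.

\begin{theorem}
\label{thm:radial}
Fix $\nu$ with polynomial tails, and let $K^\nu$ be the corresponding kernel
matrix.  For the parameters of Theorem~\ref{thm:optimal}, there is an oblivious
random map with $\Ot(\varepsilon^{-2}s)$ features and evaluation time
$\Ot(\varepsilon^{-2}s(1+\nnz(x)))$ that gives an
$(\varepsilon,\lambda)$-approximation of $K^\nu$ with probability at least
$1-\delta$ whenever $s_\lambda(K^\nu)\leq s$.
\end{theorem}

\begin{proof}
Put $\gamma=\varepsilon\min\{1,\lambda\}/(4n^2)$.  Choose $O(\log\Gamma)$
disjoint intervals of the form $[a,2a)$ that carry all but $\gamma/2$ of the
mass of $\nu$, and choose an integer $p=O(\log\Gamma)$ with
$3^{1-p}\leq\gamma/2$.  By Carath\'eodory's theorem, the restriction of $\nu$ to
$[a,2a)$ has the same moments of degrees $0,\ldots,p-1$ as some positive measure
with at most $p$ atoms in $[a,2a]$.

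For $u\geq0$, the function $\tau\mapsto e^{-u\tau}$ is bounded by one on the
complex disc with center $3a/2$ and radius $3a/2$.  By Cauchy's estimate, its
Taylor polynomial of degree $p-1$ at $3a/2$ has error at most
$\frac32\cdot3^{-p}$ on $[a,2a]$.  Replacing the restriction of $\nu$ by the
atoms therefore changes the integral of $e^{-u\tau}$ by at most
$3^{1-p}\nu([a,2a))$.  Altogether we obtain $J=O(\log^2\Gamma)$ atoms $\beta_j$
with weights $0<w_j\leq1$ such that $K'=\sum_jw_jK_{\beta_j}$ differs from
$K^\nu$ by at most $\gamma$ in each entry.  The atoms depend only on $\nu$ and
$\gamma$, and we regard them as part of the description of the map.

We have $\|K'-K^\nu\|\leq\varepsilon\lambda/(4n)$.  The function
$u\mapsto u/(u+\lambda)$ is increasing and $(1/\lambda)$-Lipschitz on
$[0,\infty)$, so Weyl's inequality gives $s_\lambda(K')\leq s+1\leq2s$.  With
$\lambda_j=\lambda/(Jw_j)\geq\lambda/J$, it follows that
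\[
  s_{\lambda_j}(K_{\beta_j})=s_{\lambda/J}(w_jK_{\beta_j})
  \leq J\,s_\lambda(w_jK_{\beta_j})\leq J\,s_\lambda(K')\leq2Js.
\]
For each $j$, take the map $\varphi_j$ of Theorem~\ref{thm:fast} with parameters
$\min\{n,2Js\}$, $\lambda_j$, $\varepsilon/2$, and $\delta/J$.  Let $\varphi(x)$
be the concatenation of the vectors $\sqrt{w_j}\,\varphi_j(\sqrt{\beta_j}\,x)$.
If all $J$ maps succeed, then summing their guarantees gives
$\pm(\widetilde K-K')\preceq\frac\varepsilon2(K'+\lambda I)$.  Together with
$\|K'-K^\nu\|\leq\varepsilon\lambda/4$, this implies
$\pm(\widetilde K-K^\nu)\preceq\varepsilon(K^\nu+\lambda I)$.
\end{proof}

\subsection{Regression in one pass}
\label{sec:regression}

Given labels $y\in\R^n$, kernel ridge regression minimizes
$\|Kc-y\|^2+\lambda c^\T Kc$ over $c\in\R^n$.  The optimal value is
$\mathrm{OPT}=\lambda y^\T(K+\lambda I)^{-1}y$, and the vector of fitted values
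is $f=y-\lambda(K+\lambda I)^{-1}y$.

\begin{theorem}
\label{thm:regression}
Let $\varepsilon\leq1/2$, suppose that $s_\lambda(K)\leq s$, and let $\varphi$
and $r$ be as in Theorem~\ref{thm:optimal}.  In one pass over the pairs
$(x_j,y_j)$, storing $O(r^2)$ numbers in addition to $\varphi$, we can compute
$v\in\R^r$ such that, with probability at least $1-\delta$,
\[
  \sum_{j=1}^n\bigl(\langle v,\varphi(x_j)\rangle-f_j\bigr)^2
  \leq4\varepsilon^2\,\mathrm{OPT}.
\]
\end{theorem}

\begin{proof}
Let $Z$ have columns $\varphi(x_j)$.  Accumulate $ZZ^\T$ and $Zy$, and return
$v=(ZZ^\T+\lambda I)^{-1}Zy$.  Then
$Z^\T v=y-\lambda(\widetilde K+\lambda I)^{-1}y$.  Put
$B=(K+\lambda I)^{-1/2}$ and $M=B(\widetilde K+\lambda I)B$.  If $\varphi$
succeeds, then $\|M-I\|\leq\varepsilon$ and hence
$\|M^{-1}-I\|\leq2\varepsilon$.  Therefore
\[
  \|Z^\T v-f\|=\lambda\|B(M^{-1}-I)By\|
  \leq2\varepsilon\sqrt\lambda\,\|By\|=2\varepsilon\sqrt{\mathrm{OPT}}.\qedhere
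\]
\end{proof}

\section*{Declaration of AI use}

An AI system found the results and wrote this paper.  The proofs have not been
reviewed by a human.

\end{document}
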